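# De Giorgi's conjecture for fully nonlinear equations in dimensions three to eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that monotone solutions of $F(D^2u)=f(u)$ with pointwise limits $\pm1$ are one-dimensional in $\mathbb R^3$, for every uniformly elliptic $F$ that admits the same one-dimensional profile in all directions. For rotationally invariant $F\in C^1$, and for $F$ with ellipticity ratio close to one, we prove the same conclusion in the optimal range $n\le8$.

## 1. Introduction

We study viscosity solutions $u:\mathbb R^n\to[-1,1]$ of

$$F(D^2u)=f(u),\qquad u\text{ nondecreasing in }x_n,\qquad \lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\ \text{ for each }x'.\tag{1}$$

The limits are not assumed to be uniform. The hypotheses are those of [DS, S2]:

* **(H1)** $F(0)=0$ and $\lambda\operatorname{tr}M'\le F(M+M')-F(M)\le\Lambda\operatorname{tr}M'$ for $M'\ge0$.
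* **(H2)** $f\in C^1([-1,1])$, $f(\pm1)=0$ and $f'(\pm1)>0$.
* **(H3)** There is $g\in C^2(\mathbb R)$ with $g'>0$, $g(0)=0$ and $g(\pm\infty)=\pm1$, such that $g(x\cdot\xi)$ solves the equation for every unit vector $\xi$.

Fix $L\ge1$ such that $|f'|\le L$, $f'\ge1/L$ within distance $1/L$ of $\pm1$, and $g'\ge(1-|g|)/L$. Such an $L$ exists by (3) below.

**Previous results.** For $\Delta u=u^3-u$, De Giorgi's conjecture was proved by Ghoussoub and Gui [GG] for $n=2$, by Ambrosio and Cabré [AC] for $n=3$, and by Savin [S1] for $n\le8$ under the limit assumption in (1). It fails for $n\ge9$, by del Pino, Kowalczyk and Wei [DKW]. In 2026 the limit assumption was removed for $n=4$ [CF, LL], and a proof through dimension eight was announced [O]. An anisotropic version in $\mathbb R^4$ appears in [CLL]. All of these results concern variational equations.

For fully nonlinear equations, De Silva and Savin [DS] settled $n=2$, without needing the limits, after a conditional result of Dolbeault and Monneau [DM]. For $n\ge3$, the results I know of assume that the interface is already geometrically controlled. Savin [S2] proved that solutions of (1) are one-dimensional if the zero set is assumed to be Lipschitz, flat, or bounded on one side by a hyperplane. Birindelli and Demengel [BD] and Farina and Valdinoci [FV] treated uniform limits. The following theorem makes no such assumption.

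**Theorem.** *Assume (H1)–(H3) and one of the following:*

* *(a) $n=3$;*
* *(b) $3\le n\le8$, $F\in C^1$, and $F(O^TMO)=F(M)$ for all orthogonal $O$;*
* *(c) $3\le n\le8$, $\lambda=1$ and $\Lambda\le1+\varepsilon(n,L)$, for a suitable $\varepsilon(n,L)>0$.*

*Then every solution of (1) has the form $g(x\cdot e+t_0)$ with $|e|=1$.*

Part (a) needs no smoothness, convexity or rotational invariance of $F$. For example, it covers Pucci's operator $\mathcal M^+_{\lambda,\Lambda}$ for every ratio $\Lambda/\lambda$, whenever $\int_{-1}^s(f^+/\Lambda-f^-/\lambda)$ is positive for $|s|<1$ and vanishes at $s=1$. Part (b) contains Savin's theorem on monotone solutions of the Allen–Cahn equation. By [DKW], the bound $n\le8$ in (b) and (c) is sharp. I do not remove the limit assumption, and I do not treat arbitrary $F$ when $n\ge4$.

**Method.** The key idea of [DS] is to slide a radial barrier that is a supersolution except on one level set, and then to apply Harnack's inequality at the contact point. We use it to show that wherever a ball of radius $\rho$ touches a smoothed interface, *all* principal curvatures are $O(1/\rho)$.

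The main obstacle for $n\ge3$ is that, without an energy, many sheets of the interface might collapse together at large scales. Proposition 5 excludes this. It is an Alexandrov–Bakelman–Pucci argument for the foliation by vertical translates of the interface, in which a pigeonhole choice of radius makes the Jacobian bound asymptotically equal to one. We then prove improvement of flatness, following the scheme of [S1], and classify the blow-down limits.

**Conventions.** Constants $c,C$ depend only on $n,\lambda,\Lambda,L$ unless stated otherwise, and $t^-=\max(-t,0)$. Replacing $u(x),F(M),f(s)$ by $-u(-x),-F(-M),-f(-s)$ preserves the hypotheses and exchanges the phases. Thus each statement about one phase also holds for the other.

## 2. The contact estimate

We use the following standard facts [CC, CIL, T]: interior $C^{1,\alpha}$ estimates; the viscosity inequalities
$$\mathcal M^-(D^2(u_1-u_2))\le f(u_1)-f(u_2)\le\mathcal M^+(D^2(u_1-u_2))$$
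for two solutions; and the Krylov–Safonov Harnack inequality with a bounded zeroth-order term. In particular, ordered solutions that touch coincide, so $|u|<1$.

Write $g_{z,\nu}(x)=g((x-z)\cdot\nu)$. Harnack's inequality for $g_{z,\nu}+\epsilon-u$ gives

$$u\le g_{z,\nu}+\epsilon\text{ in }B_4(z),\quad \sup_{B_1(z)}(u-g_{z,\nu})\ge0\quad\Longrightarrow\quad|u-g_{z,\nu}|\le C\epsilon\text{ in }B_2(z).\tag{2}$$

### Profiles

Define $h$ by $g'=\sqrt{2h(g)}$. Then $g''=h'(g)$, $h(\pm1)=0$, and $F(h'(s)\,\xi\otimes\xi)=f(s)$ for all unit $\xi$. So $h'$ is Lipschitz and comparable to $f$, and

$$h(s)\asymp(1-|s|)^2,\qquad h'(s)\asymp1+s\ \text{ near }s=-1.\tag{3}$$

For small $a,\delta>0$ we use variants of the two profiles in [DS]:
$$h_1(s)=h(s)+\operatorname{sgn}(s)\big(a(1-|s|+\delta)^2+\delta^2\big),\qquad h_2(s)=h(s)+\delta^2(2s-s^3).$$
By (3), each $h_i$ has a last zero $m$ in $(-1,0)$, with $1+m\asymp\delta$ and $0<h_i'(m)<h'(m)$. Moreover,
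$$h_i\ge c\big((1+s)^2-(1+m)^2\big)\text{ on }[m,0),\qquad h_i\ge c\big((1-s)^2+\delta^2\big)\text{ on }(0,1].$$
Hence $s\mapsto\int_0^s(2h_i)^{-1/2}$ maps $[m,1]$ into $[-T,T]$, where $T=C|\log\delta|$. Let $G_i$ be its inverse, extended to $\mathbb R$ by the constants $m$ and $1$.

We have $|G_1-g|\le C(a+\delta)$ on $[-5,5]$. Where $m<G_i<1$ (and $G_1\ne0$ if $i=1$), the identities $G_i'=\sqrt{2h_i(G_i)}$ and $G_i''=h_i'(G_i)$ give

$$G_1''<h'(G_1)-caG_1',\qquad G_2''\le h'(G_2)+C\delta^2G_2'.\tag{4}$$

The second inequality uses that $2-3s^2<0$ near $\pm1$.

A function $G_i\circ d$, with $d\in C^2$, cannot touch a solution from above at a point where its value is $m$ and $|\nabla d|=1$. Indeed, it is itself touched from above there by a $C^2$ function with Hessian $b\,\nabla d\otimes\nabla d$ for some $b<h'(m)$, and $F(b\,\nabla d\otimes\nabla d)<f(m)$.

### The smoothed interface

Fix a radial mollifier $\eta$, positive exactly on $B_1$. Put
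$$c_0=\int g(x_1)\eta(x)\,dx,\qquad v=u*\eta-c_0,\qquad \bar g(t)=\int g(t+x_1)\eta(x)\,dx-c_0.$$
Then $\bar g(0)=0$ and $\bar g'\ge c$ on $[-1,1]$. The strong maximum principle makes $u$ strictly increasing in $x_n$, so $\partial_nv>0$. Therefore $Z=\{v=0\}$ is a smooth entire graph $x_n=\gamma(x')$.

Let $w=x_n-\gamma(x')$ and $\nu=\nabla w/|\nabla w|$. The level sets of $w$ are the vertical translates of $Z$. Let $\kappa(x)$ be the largest absolute value of a principal curvature at $x$ of the level set through $x$.

**Lemma 1.** *There are $C_0,C_1$ with the following property. Let $R\ge C$, $e^{-cR}\le\delta\le1/R$, $a=C_0/R$ and $\sigma=C_1/R$, and put $U(x)=G_1(|x-p|-R+\sigma)$. Let $K\subset K'$ be compact sets with $K+B_4\subset K'$. If $v<0$ on $B_R(p)\cap K'$ and $u<U$ on $K'\setminus K$, then $u<U$ on $K'$.*

*Proof.* Choose $c$ so that $T\le R/4$. Then $U=m$ on $B_{R/2}(p)$. Where $U\notin\{m,0,1\}$, (4) gives
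$$F(D^2U)<f(U)+\big(-c\lambda a+2n\Lambda/R\big)G_1'\le f(U)$$
if $C_0$ is large.

The solutions $u_t=u(\cdot-te_n)$ decrease to $-1$ locally uniformly as $t\to\infty$. If the conclusion fails, some $u_t$ with $t\ge0$ satisfies $u_t\le U$ on $K'$, with equality at a point $z$. This point lies in $K$, and the only possible contact value is $U(z)=0$.

Let $\xi=(z-p)/|z-p|$. On $B_4(z)$ we have $U\le g_{z,\xi}+C/R$, with $C$ independent of $C_1$. By (2) and $u\ge u_t$,
$$v(z+\sigma\xi/2)\ge\bar g(\sigma/2)-C/R>0$$
if $C_1$ is large. But $z+\sigma\xi/2\in B_R(p)\cap K'$, a contradiction. ∎

**Corollary 2.** *If $v<0$ in $B_R(p)$, then $u(p)\le-1+Ce^{-cR}$.*

*Proof.* For large $R$, take $\delta=e^{-cR}$, $K=\overline B_{2R}(p)$ and $K'=\overline B_{3R}(p)$. ∎

**Proposition 3.** *There are $\rho_0,C_*$ such that, for $\rho\ge\rho_0$ and $z\in\mathbb R^n$,*
$$w<w(z)\ \text{ in }B_\rho(z-\rho\nu(z))\cap B_{\rho^{2/3}}(z)\quad\Longrightarrow\quad\kappa(z)\le C_*/\rho.$$

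*Proof.* After a vertical translation, assume $z\in Z$. Write $\nu=\nu(z)$ and $r=\rho^{2/3}$. We apply Lemma 1 with
$$R=\rho/2,\quad p=z-R\nu,\quad\delta=1/R,\quad K=\overline B_{r/2}(z),\quad K'=\overline B_{3r/4}(z).$$
Suppose $x\in K'\setminus K$ and $U(x)<1$. Then $|x-p|\le R+T$, so
$$|x-z+\rho\nu|^2-\rho^2=2(|x-p|^2-R^2)-|x-z|^2\le C\rho\log\rho-r^2/4\le-r^2/8.$$
Thus $v<0$ in the ball of radius $\rho^{1/3}/16$ about $x$. Corollary 2 gives $u(x)<m\le U(x)$, and Lemma 1 applies.

It follows that $u\le g_{z,\nu}+C/\rho$ in $B_4(z)$. Since $v(z)=0$, the function $u-g_{z,\nu}$ has $\eta$-average zero on $B_1(z)$. So (2) gives $|u-g_{z,\nu}|\le C/\rho$ in $B_2(z)$. Convolving with $\eta$,
$$\|v-\bar g((\cdot-z)\cdot\nu)\|_{C^2(B_1(z))}\le C/\rho .$$
Since $\bar g'(0)\ge c$, the curvature bound follows. ∎

## 3. Limits at large scales

Consider affine maps
$$A_k(y,s)=x_k+O_k(l_ky,\theta_ks),\qquad(y,s)\in\mathbb R^{n-1}\times\mathbb R,$$
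where $O_k$ is orthogonal and $l_k\to\infty$. We use two types of sequences:

* *blow-downs*, with $\theta_k=l_k$ and $O_k=I$;
* *flat rescalings*, with $\theta_k/l_k\to0$ and $\theta_k/l_k^{4/5}\to\infty$.

Put $\rho_k=l_k^2/\theta_k$. In both cases $\rho_k^{2/3}=o(\theta_k)$, so the neighbourhood required in Proposition 3 shrinks to a point after rescaling.

Let $P_k=A_k^{-1}\{v\ge0\}$ and $N_k=A_k^{-1}\{v\le0\}$. Along a subsequence they converge in the local Hausdorff sense to closed, possibly empty, sets $P,N$ with $P\cup N=\mathbb R^n$. Then $A_k^{-1}Z$ converges to $\Gamma=P\cap N$.

Let $\mathcal C$ be the class of pairs $(P,N)$ obtained from blow-downs, and $\mathcal F$ the class obtained from flat rescalings. Both are closed under translations, dilations and limits. In $\mathcal F$ we may dilate $y$ and $s$ separately. In $\mathcal C$ we have $P+te_n\subset P$ and $N-te_n\subset N$ for $t\ge0$. We call $(P,N)$ a *half-space* if $P,N$ are opposite closed half-spaces.

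A $C^2$ hypersurface *touches* a closed set $Q$ at a common point if $Q$ lies locally on one side of it. Its principal curvatures $\mu_i$ are counted as positive when it bends toward that side. We say that $Q$ satisfies (V) if every touching hypersurface satisfies, at the contact point,

$$\max_i\mu_i\le C_*\big(\min_i\mu_i\big)^-.\tag{V}$$

For $\mathcal F$, we test only with graphs $s=\psi(y)$, and replace the curvatures by the eigenvalues of $D^2\psi$ (of $-D^2\psi$ for $N$). By the usual perturbation to strict contact, (V) in an open set is stable under local Hausdorff limits.

Fix $\beta>C_*$. The Hessian of $|y|^{-\beta}$ has eigenvalues in the ratio $(\beta+1):-1$. Thus sufficiently flat graphs of positive multiples of $|y|^{-\beta}$ cannot touch from below a set satisfying (V).

**Lemma 4.**

1. *If $(P,N)\in\mathcal C$ and $P$ meets a bounded open set $\Omega$, there is $(P',N')\in\mathcal C$ with $P'\subset P$, $P'\cap\Omega=\emptyset$ and $P'\cap\partial\Omega\ne\emptyset$.*
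2. *For pairs in $\mathcal C$ or $\mathcal F$, both $P$ and $N$ satisfy (V).*
3. *Let $\Pi$ be a connected open subset of the hyperplane $\{s=0\}$. If, near $\Pi$, a closed set $Q$ satisfies (V) and lies in $\{s\ge0\}$, then $Q\cap\Pi$ is empty or equal to $\Pi$.*

*Proof.* (1) Let $t_k\ge0$ be the largest $t$ for which $P_k+te_n$ meets $\overline\Omega$. It is finite because $Z$ is an entire graph. Take a limit of these translates.

(2) Suppose the graph of $\psi$ touches $P$ from below. For $\mathcal C$, use orthonormal coordinates in which $\nabla\psi=0$ at contact. Let $q$ be the second-order Taylor polynomial of $\psi$, with its Hessian lowered by $\epsilon I$. The contact is now strict, so graphs $q+o(1)$ touch $P_k$ at points converging to the contact point.

In the original variables these graphs have Hessian $D^2q/\rho_k$, and slope $o(1)$ at contact. If $b>0$ and $D^2q\ge-bI$, the tangent ball of radius $\rho_k/b$ lies below the graph. Proposition 3 bounds the curvatures of $Z$ there by $C_*b/\rho_k$. Since $Z$ lies above the graph, $D^2q\le C_*bI$. Minimize over $b$ and let $\epsilon\to0$.

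(3) Otherwise there is a closed ball $\{|y-y_0|\le r\}\subset\Pi$ that meets $Q$ only at one boundary point $z$. Let $B$ be a small closed ball about $z$. For small $\epsilon$, the function $s-\epsilon(|y-y_0|^{-\beta}-r^{-\beta})$ is positive on $Q\cap\partial B$ and vanishes at $z$. Its minimum on $Q\cap B$ is therefore interior, contradicting (V). ∎

The next proposition replaces the energy estimates of the variational theory.

**Proposition 5.**

1. *For a blow-down, $|D\setminus P_k|\to0$ for each compact $D\subset P$. Moreover $|\Gamma|=0$, $P=\overline{N^c}$ and $N=\overline{P^c}$.*
2. *For a flat rescaling, suppose that $P\cap\{|y|<1\}$ lies in $\{s\ge0\}$ and meets $\{s=0\}$. Then $|D\setminus P_k|\to0$ for each compact $D\subset\{|y|<1,\ s>0\}$.*

*Proof.* Put $e=0$ in case (1) and $e=O_k(0,1)$ in case (2). Fix a small $r>0$, let $\rho=r\rho_k$, and define
$$\Psi(x)=x+\rho(e-\nu(x)),\qquad b_k(x)=\rho_k\kappa(x)+\frac{\rho_k}{\theta_k}\big(1-\nu(x)\cdot e\big).$$
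The function $b_k$ does not depend on $r$. The eigenvalues of $D\nu$ are zero and, up to sign, the principal curvatures of the level sets. Hence

$$|\det D\Psi|\le(1+rb_k)^{n-1}.\tag{5}$$

We transport $w,b_k,\Psi$ to the variables $(y,s)$. This does not change the Jacobian.

For $p\in D$, take the closed ball of radius $\rho$ centred at $A_kp-\rho e$, and let $K_p$ be its preimage under $A_k$. In case (2), also intersect $K_p$ with $\{s\ge-1\}$.

For large $k$, every $K_p$ meets $P_k$. In case (1) this holds because $K_p=\overline B_r(p)$. In case (2), writing $p=(y_p,s_p)$,
$$K_p=\{s\ge-1:\ |y-y_p|^2+(\theta_k/l_k)^2(s-s_p)^2\le2r(s_p-s)\}.$$
This set contains a neighbourhood of $(y_p,0)$ of size independent of $p$ and $k$, and $(y_p,0)\in P$ by Lemma 4(3).

Let $z$ maximize $w$ on $K_p$. Then $z\in P_k$. In case (2) it follows that $s(z)\ge-1/2$ for large $k$. Since $\nabla w\ne0$, the point $z$ lies on the spherical part of $\partial K_p$, the outer normal of the original ball there is $\nu$, and $w<w(z)$ in the interior of $K_p$. Thus $p=\Psi(z)$, and Proposition 3 gives $\rho\kappa(z)\le C_*$.

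In case (1), $|z-p|=r$. In case (2),
$$|y(z)-y_p|\le C_D\sqrt r,\qquad s_p-s(z)=r\frac{\rho_k}{\theta_k}(1-\nu\cdot e)\le rb_k(z).$$
In both cases $rb_k(z)\le C_D$, and $z$ lies in a fixed bounded set $D'$. Given $\epsilon\in(0,1)$, there is also $r_\epsilon$ such that, if $r\le r_\epsilon$ and $rb_k(z)\le\epsilon$, then $z$ lies in the $2\epsilon$-neighbourhood $D_{2\epsilon}$ of $D$. The area formula and (5) give, for large $k$,

$$|D|\le(1+\epsilon)^{n-1}|P_k\cap D_{2\epsilon}|+(1+C_D)^{n-1}\big|D'\cap\{\epsilon<rb_k\le C_D\}\big|.$$

Apply this with $r_j=r_\epsilon(\epsilon/C_D)^j$ for $j=1,\dots,J$. The sets $\{\epsilon<r_jb_k\le C_D\}$ are pairwise disjoint, so one of them occupies at most $|D'|/J$ of $D'$. Let $k\to\infty$, then $J\to\infty$, then $\epsilon\to0$. This proves $|D\setminus P_k|\to0$.

In case (1), apply this to compact subsets of $\Gamma$, for both phases. Since $|P_k\cap N_k|=0$, we get $|\Gamma|=0$. Finally, let $z_0\in P$. For large $k$, all balls $\overline B_r(p)$ with $p\in B_{r/2}(z_0)$ meet $P_k$. The same contact argument gives $|B_{r/2}|\le C|P_k\cap\overline B_{2r}(z_0)|$, and hence $|P\cap\overline B_{2r}(z_0)|>0$. Thus $N^c=P\setminus\Gamma$ is dense in $P$. ∎

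**Corollary 6.** *Let $(P,N)\in\mathcal F$ satisfy $P\subset\{s\ge-1\}$ and $N\subset\{s\le1\}$ over $\{|y|<1\}$. Then, over this ball, $P=\{s\ge\varphi\}$ and $N=\{s\le\varphi\}$ for a continuous function $\varphi$.*

*Proof.* There is $\epsilon>0$, independent of the pair, such that over $\{|y|<1/2\}$ either $P\subset\{s\ge-1+\epsilon\}$ or $N\subset\{s\le1-\epsilon\}$. Otherwise we obtain a limit pair in $\mathcal F$ in which $P$ meets $\{s=-1\}$ and $N$ meets $\{s=1\}$. By Proposition 5(2), both $P_k$ and $N_k$ then fill $\{|y|<1,|s|<1\}$ in measure. This contradicts $|P_k\cap N_k|=0$.

Iterating about any $y_0$ shows that $\sup_Ns-\inf_Ps$, taken over $\{|y-y_0|<r\}$, tends to zero with $r$. Since $P\cup N=\mathbb R^n$, the result follows. ∎

## 4. Facts about graphs

Let $\phi$ be locally Lipschitz and in $W^{2,2}_{\rm loc}$. Denote its epigraph by $E$, and put
$$H[\phi]=\operatorname{div}\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}}.$$
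Its upward unit normal, extended vertically, is a unit field $X$ with $\operatorname{div}X=-H$. Let $0\le\zeta\in C_c^\infty$, and let $Y$ have locally finite perimeter. Integrating $\operatorname{div}(\zeta X)$ over $E$ and over $Y$ gives

$$\int\zeta|D\chi_E|\le\int\zeta|D\chi_Y|+\int_{E\triangle Y}|\nabla\zeta|+\int_{E\setminus Y}\zeta H^++\int_{Y\setminus E}\zeta H^-.\tag{6}$$

We use the classical Bernstein theorem in the following form [Gi, Ch. 17].

**(B)** *If $n\le8$, a locally perimeter-minimizing set $E\subset\mathbb R^n$ with $E+te_n\subset E$ for $t>0$ is, up to a null set, empty, all of $\mathbb R^n$, or a half-space.*

For $n\le7$ this follows from Simons' theorem. For $n=8$, a tangent cone at infinity is smooth away from its vertex. On its connected link, $\nu_n\ge0$ solves $\Delta\nu_n+|A|^2\nu_n=0$, where $A$ is the second fundamental form. So either $A=0$, or the cone is invariant along $e_n$ and hence is also smooth at its vertex. The cone is therefore flat, and the monotonicity formula gives (B).

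By Proposition 5(1), if $(P,N)\in\mathcal C$, $\Gamma\ne\emptyset$ and $P$ minimizes perimeter, then $(P,N)$ is exactly a half-space.

The next lemma is two-dimensional. Let $\mathbf a(\xi)$ denote either $\xi$ or $\xi/\sqrt{1+|\xi|^2}$. Let $\mu_1\le\mu_2$ be the eigenvalues of $D(\mathbf a(\nabla\phi))$. These are the Hessian eigenvalues or the principal curvatures, respectively.

**Lemma 7.** *Let $\varphi$ be continuous near a closed disc in $\mathbb R^2$. Suppose its epigraph and subgraph satisfy (V), with some constant, for these eigenvalues. Then on the disc $\varphi$ is a uniform limit of Lipschitz $W^{2,2}$ functions satisfying*

$$\mu_1^2+\mu_2^2\le-C\mu_1\mu_2\quad\text{a.e.},\tag{7}$$

*where $C$ depends only on the constant in (V).*

*Proof.* Lower a sup-convolution of $\varphi$ slightly, and raise an inf-convolution slightly. We obtain Lipschitz functions $p<q$, arbitrarily close to $\varphi$, with $p$ semiconvex and $q$ semiconcave. By translation invariance, $-\mu_1\le C\mu_2^+$ a.e. for $p$, and $\mu_2\le C\mu_1^-$ a.e. for $q$. Multiply both by a cutoff equal to one on the disc, and regard $p\le q$ as functions on a large torus. Let $L'$ bound their Lipschitz constants.

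Modify $\mathbf a$ for $|\xi|>L'+1$ so that it is the gradient of a smooth uniformly convex function with bounded Hessian. By convex minimization and elliptic regularity, there is a $C^2$ solution of
$$\operatorname{div}\mathbf a(\nabla\phi_j)=j(\phi_j-q)^+-j(p-\phi_j)^++\phi_j/j.$$
Comparison with $\phi_j(\cdot+\xi)+L'|\xi|$ gives $|\nabla\phi_j|\le L'$, so the modification plays no role. At a positive maximum of $p-\phi_j$, semiconvexity bounds $D^2\phi_j$ from below. Hence $j(p-\phi_j)^+$ is bounded independently of $j$, and so is $j(\phi_j-q)^+$. Thus $\phi_j$ is bounded in $W^{2,2}$.

A subsequence converges to $\phi$ with $p\le\phi\le q$. It satisfies $\mu_1+\mu_2\le0$ a.e. on $\{\phi<q\}$, and $\mu_1+\mu_2\ge0$ a.e. on $\{\phi>p\}$. This gives (7) between the obstacles.

Almost everywhere on $\{\phi=p\}$, the first and second derivatives of $\phi$ and $p$ agree. At such points in the disc, $\mu_2\le-\mu_1\le C\mu_2^+$, which gives (7). The set $\{\phi=q\}$ is symmetric. ∎

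When $\mathbf a(\xi)=\xi$, (7) says that $(\partial_2\phi,\partial_1\phi)$ is quasiregular, with a fixed distortion bound. Such maps satisfy interior Hölder estimates, are closed under locally uniform limits, and are open or constant [AIM; GT, Ch. 12]. With interpolation, we obtain for $\varphi$ satisfying the Hessian form of (V) in $B_1\subset\mathbb R^2$:

$$\|\varphi\|_{C^{1,\alpha}(B_{1/2})}\le C\|\varphi\|_{L^\infty(B_1)},\qquad\nabla\varphi\text{ is open or constant}.\tag{8}$$

## 5. Limits in the rotationally invariant case

Assume (b). For large $l$, let $G=G_2$ with $\delta=1/l$, and define
$$E_l=\bigcup_{u(x)\ge m}\overline B_{r(x)}(x),\qquad r(x)=T+1+G^{-1}(u(x))\in[1,2T+1].$$
This is a closed epigraph of a locally bounded function. It contains $\{v\ge0\}$. By Corollary 2, it lies within distance $C\log l$ of that set.

**Lemma 8.** *For each $\epsilon\in(0,1)$ there is $\rho_\epsilon$ such that the following holds when $\rho_\epsilon\le\rho\le l^{3/2}$. A hypersurface satisfies $\sum\mu_i\le\epsilon/\rho$ at the contact point if either*

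1. *it touches $E_l$ and all $\mu_i\ge-1/\rho$; or*
2. *it touches $E_l+\overline B_\rho$.*

*Proof.* Use orthonormal coordinates in which the contact point is $0$ and the set lies locally in $\{s\ge q(y)\}$, with $q(0)=0$ and $\nabla q(0)=0$. Let $e=(0,1)$.

(1) One of the balls defining $E_l$ contains $0$. It must be tangent there, so its centre is $x_0=(0,r(x_0))$. If $x=(y,s)$ is near $x_0$ and $u(x)\ge m$, then $(y,s-r(x))$ is a point of $E_l$ near $0$. Therefore
$$u(y,s)\le G(s-q(y)-T-1)$$
near $x_0$, with equality at $x_0$. The inequality is trivial where $u<m$.

The contact value cannot be $m$ or $1$. So $G'>0$ there, and (4) gives
$$F(X-G'D^2q(0))\ge F(X)-C\delta^2G',\qquad X=h'(u(x_0))\,e\otimes e.$$
Suppose $\Delta q(0)>\epsilon/\rho$. Choose a matrix $M$ on $e^\perp$ with $-I/\rho\le M\le D^2q(0)$ and $\operatorname{tr}M=\epsilon/\rho$. Then $|M|\le C/\rho$. By rotational invariance, $DF(X)$ restricted to $e^\perp$ is a multiple of the identity, and the multiple is at least $\lambda$. As $X$ and $G'$ are bounded and $F\in C^1$,

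$$F(X-G'D^2q(0))\le F(X-G'M)\le F(X)-\frac{\lambda\epsilon}{2\rho}G'\tag{9}$$

for large $\rho$. This is a contradiction, since $\delta^2\le\rho^{-4/3}$.

(2) Here $(0,\rho)\in E_l$. Let $\pi$ be the orthogonal projection onto the eigenspaces of $D^2q(0)$ with eigenvalues below $-1/\rho$. For $(y,s)\in E_l$ near $(0,\rho)$, the point $(y-\pi y,\ s-\sqrt{\rho^2-|\pi y|^2})$ belongs to $E_l+\overline B_\rho$. Hence
$$s\ge q(y-\pi y)+\sqrt{\rho^2-|\pi y|^2}.$$
The graph of the right side touches $E_l$, with principal curvatures $\max(\mu_i,-1/\rho)$. Apply (1). ∎

**Proposition 9.** *In case (b), the function $\varphi$ of Corollary 6 is harmonic, and every $(P,N)\in\mathcal C$ with $\Gamma\ne\emptyset$ is a half-space.*

*Proof.* Since $\log l_k=o(\theta_k)$, the sets $A_k^{-1}E_{l_k}$ also converge to $P$. For a flat rescaling, repeat the proof of Lemma 4(2) with these sets, using Lemma 8(1) with $\rho=\rho_k/b$. This gives $\Delta\psi\le0$ whenever $\psi$ touches $\varphi$ from below. By symmetry, $\varphi$ is harmonic.

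For a blow-down, choose $r_k\to0$ slowly. By Lemma 8(2), the sets $A_k^{-1}E_{l_k}+\overline B_{r_k}$ are epigraphs of lower semicontinuous viscosity supersolutions of $H\le\epsilon_k$, with $\epsilon_k\to0$. On each compact set they eventually contain the $r_k/2$-neighbourhood of $P$, and they converge to $P$ in $L^1$.

Take inf-convolutions on large balls. These are Lipschitz and semiconcave, and satisfy $H\le\epsilon_k$ a.e. Then mollify. Under mollification $H^+$ remains bounded, by semiconcavity, and converges a.e., by Alexandrov's theorem. We thus obtain smooth functions $\phi_k$ with $H[\phi_k]^+\to0$ in $L^1_{\rm loc}$, whose epigraphs locally contain $P$ and converge to it in $L^1_{\rm loc}$.

For $Y\subset P$, (6) and lower semicontinuity give
$$\int\zeta|D\chi_P|\le\int\zeta|D\chi_Y|+\int_{P\setminus Y}|\nabla\zeta|.$$
Taking $Y=\emptyset$ shows that $P$ has locally finite perimeter. Taking $\zeta=1$ near $\overline{P\setminus Y}$ shows that removing a bounded set cannot decrease its perimeter. The same holds for $N$, which equals $P^c$ a.e. By submodularity of perimeter, $P$ is minimizing. Now apply (B). ∎

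## 6. Improvement of flatness

For a pair $(P,N)$, let $\Phi(z,r)$ be the least $t\ge0$ such that, for some unit vector $e$,
$$P\cap B_r(z)\subset\{(x-z)\cdot e\ge-tr\},\qquad N\cap B_r(z)\subset\{(x-z)\cdot e\le tr\}.$$
Write $\Phi_Z$ for this quantity for the pair $(\{v\ge0\},\{v\le0\})$.

**Proposition 10.** *In cases (a) and (b), there are $\tau,\epsilon_0\in(0,1)$ and $l_0$ such that, if $z\in Z$, $l\ge l_0$ and $\Phi_Z(z,l)\le\epsilon_0$, then*
$$\Phi_Z(z,\tau l)\le\tfrac12\max\{\Phi_Z(z,l),\,l^{-1/10}\}.$$

*Proof.* Suppose this fails along $z_k,l_k$, where $l_k\to\infty$ and $\epsilon_k=\max\{\Phi_Z(z_k,l_k),l_k^{-1/10}\}\to0$. Take the flat rescaling centred at $z_k$, with $\theta_k=\epsilon_kl_k$ and with the $s$-axis in the optimal direction.

Corollary 6 gives a limit graph $\varphi$ with $|\varphi|\le1$ and $\varphi(0)=0$. By (8) in case (a), and by harmonicity in case (b),
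$$|\nabla\varphi(0)|\le C,\qquad|\varphi(y)-\nabla\varphi(0)\cdot y|\le C|y|^{1+\alpha}\quad(|y|\le1/2).$$
Fix $\tau<1/2$ in advance so that $C\tau^\alpha\le1/4$. For large $k$, the part of $P_k$ in $A_k^{-1}B_{\tau l_k}(z_k)$ lies in $\{s\ge\nabla\varphi(0)\cdot y-\tau/3\}$. For $|s|\le2$ this follows from Hausdorff convergence, and for $|s|>2$ from the original flatness. The corresponding inclusion holds for $N_k$. Thus $\Phi_Z(z_k,\tau l_k)\le\epsilon_k/3$, a contradiction. ∎

Iterate finitely many times and pass to a blow-down limit. For some $\alpha>0$, and all $(P,N)\in\mathcal C$ and $z\in\Gamma$, we get

$$\Phi(z,r)<\epsilon_0/3\quad\Longrightarrow\quad\Phi(z,r')\le C(r'/r)^\alpha\,\Phi(z,r)\quad(0<r'<r).\tag{10}$$

This has two consequences. First, if some blow-down of $(P,N)$ about a point of $\Gamma$ is a half-space, then so is $(P,N)$. Second, call $z\in\Gamma$ *regular* if some blow-up at $z$ is a half-space. Then (10) applies at all nearby points of $\Gamma$, so near $z$ the set $\Gamma$ is a $C^{1,\alpha}$ graph separating $P$ from $N$.

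## 7. Limits in dimension three

**Proposition 11.** *If $n=3$, every $(P,N)\in\mathcal C$ with $\Gamma\ne\emptyset$ is a half-space.*

For smooth entire graphs, the corresponding statement is Simon's Bernstein theorem for equations of mean curvature type [Si]. Here we must also exclude vertical and singular limits, such as two crossing planes. We write $D_r$ for the planar disc of radius $r$ about $0$, and freely rotate the horizontal coordinates.

*Proof.* **Step 1. If the vertical plane $\{x_1=0\}$ misses $P$, then $P_+=P\cap\{x_1>0\}$ is empty or a half-space.**

Suppose $P_+\neq\emptyset$ and let $b=\inf_{P_+}x_1$. We first show that $P_+$ contains the plane $\{x_1=b\}$.

If not, translate in $y=(x_2,x_3)$ so that $[b,b+\epsilon]\times\{0\}$ misses $P_+$ for some $\epsilon>0$. Define the lower semicontinuous functions
$$p_R(y)=\min\big\{1,\ \inf\{(x_1-b)/\epsilon:(x_1,Ry)\in P_+\}\big\}\ge0.$$
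By monotonicity, $p_R=1$ on the ray $\{0\}\times(-\infty,0]$.

Put $\psi=|y-(-1,-3)|^{-\beta}-2^{-\beta}$ on the region $\{y_1\ge0,\ |y-(-1,-3)|\le2\}$. We have $\psi<1$ there, and $\psi\le p_R$ on its boundary. A negative minimum of $p_R-\psi$ would give a translate of the graph $x_1=\epsilon\psi(y/R)$ touching $P$. For large $R$ this contradicts (V).

So $p_R\ge c_1$ on the disc of radius $1/4$ about $y_*=(1/2,-3)$, for a fixed $c_1\in(0,1)$. Compare in the same way with $c_14^{-\beta}(|y-y_*|^{-\beta}-5^{-\beta})$ on the annulus $1/4\le|y-y_*|\le5$. This gives $p_R\ge c_2>0$ on $D_1$, with $c_2$ independent of $R$. Letting $R\to\infty$ contradicts the definition of $b$. Hence $P_+\supset\{x_1=b\}$, and in particular $b>0$.

Now suppose that a closed ball $B'\subset\{x_1>b\}$ misses $P$. Take a ball $B''$ centred on $\{x_1=b\}$, with radius less than both $b$ and the distance from $B'$ to this plane. Let $\Omega$ be the interior of the convex hull of $B'\cup B''$, and take $P'\subset P$ from Lemma 4(1).

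By the first part, $P'_+$ contains the plane $\{x_1=b'\}$, where $b'=\inf_{P'_+}x_1\ge b$. This plane misses $\Omega$, so $b'\ge\max_{B'}x_1$. A point of $P'\cap\partial\Omega$ must therefore lie in $B'$, a contradiction.

**Step 2. If a vertical cylinder in $\mathcal C$ has $\Gamma\neq\emptyset$ and is not a half-space, then $\mathcal C$ contains a cylinder over finitely many alternating sectors, each of angle less than $\pi$.**

Write $P=P_0\times\mathbb R$, and define $N_0,\Gamma_0$ similarly. Call the components of $\mathbb R^2\setminus\Gamma_0$ *cells*. Each is a component of $P_0^c$ or of $N_0^c$.

Cells are convex. Otherwise, say for $P_0^c$, there is a triangle with two sides in the cell whose interior meets $P_0$. Pushing a slightly curved arc from their common vertex gives a strictly convex curve touching $P_0$. The cylinder over this curve contradicts (V).

If a boundary point of a cell is not a corner, then after blowing up there, one of $P,N$ misses an open vertical half-space. By Step 1, the point is regular. Near it, $\Gamma_0$ is a curve with a convex cell on each side, so it is straight. By connectedness, a line or open ray in the boundary of a cell has a single cell of the opposite phase along its other side.

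No cell is a strip. Its two neighbours would be strips or half-planes of the opposite phase, contradicting Step 1. It follows that the angles of all sector-shaped cells of cylinders in $\mathcal C$ have a positive lower bound. Otherwise suitable translates and dilates would converge to a cylinder having a strip as a cell.

In the given cylinder, a cell without corners would be a strip or a half-plane. The latter is excluded by Step 1. So some cell has a corner. Blow up there, making the cell a sector with vertex $0$. Its neighbour along one side is convex and has $0$ on its boundary. A further blow-up makes this neighbour a sector too, of angle less than $\pi$ by Step 1, and preserves the first sector. Continue around $0$. The lower bound on angles makes the process end after finitely many steps.

**Step 3. The configuration in Step 2 is impossible.**

Apply Lemma 4(1) with $\Omega=D_1\times(-1,0)$. We obtain a nonempty $P'\subset P$ that, by monotonicity, misses $D_1\times(-\infty,0)$. By Proposition 5(1), $P'$ has a point off the vertical axis. This point lies over a closed sector $S$ of $P_0$, which we write as $S=\{|x_2|\le Mx_1\}$.

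Let $Q=P'\cap(S\times\mathbb R)$. Since the phases alternate, $Q$ agrees with $P'$ near each of its points off the axis. So $Q$ satisfies (V) outside the upward ray $\ell=\{0\}\times[0,\infty)$. Set
$$b=\inf\Big\{\frac{x_3+1}{x_1}:x\in Q,\ x_1>0\Big\}\in[-\infty,\infty),$$
and choose a minimizing sequence $z_j$.

Suppose first that a subsequence converges to $z$. Then $x_1(z)>0$, because $x_3+1\ge1$ on $Q$ near the axis. So $b$ is finite, and the plane $x_3+1=bx_1$ touches $Q$ at $z$. By Lemma 4(3), $Q$ contains the half of this plane where $x_1>0$. This contradicts $Q\subset S\times\mathbb R$.

Otherwise $|z_j|\to\infty$. Pass to limits $Q/|z_j|\to Q'$ and $z_j/|z_j|\to z\in Q'$. The set $Q'\subset S\times\mathbb R$ satisfies (V) outside $\ell$.

If $x_1(z)>0$, then $b$ is finite and the plane $x_3=bx_1$ touches $Q'$ at $z$. This gives the same contradiction. If $x_1(z)=0$, then $z=\pm e_3$, and $b<\infty$ forces $z=-e_3\notin\ell$. The plane $x_1=0$ touches $Q'$ there, so $Q'$ contains a disc in that plane. Again this contradicts $Q'\subset S\times\mathbb R$.

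Thus the proposition holds for vertical cylinders.

**Step 4. Either $(P,N)$ is a half-space or $\Gamma$ is an entire continuous graph.**

As $t\to+\infty$, the pairs $(P-te_3,N-te_3)$ converge monotonically to a cylinder $(P^+,N^+)\in\mathcal C$, with $P\subset P^+$. If $N$ contains a vertical line, then $N^+\ne\emptyset$. In that case $P^+$ is a vertical half-space, and Step 1 shows that $P$ is a half-space. The case where $P$ contains a vertical line is symmetric.

Assume that neither contains a vertical line. Over compact sets, $N$ is then bounded above and $P$ is bounded below. Each vertical line meets $\Gamma$ in a nonempty compact interval.

Suppose one such interval is nondegenerate, and let $z$ be its upper endpoint. In a blow-up at $z$, the set $P$ contains a vertical line. By the preceding argument, $z$ is regular, with a vertical tangent plane. Locally we may write $P=\{x_1\ge\varphi(x_2,x_3)\}$, where $\varphi\in C^1$, $\partial_3\varphi\le0$, and $\partial_3\varphi=0$ at $z$.

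For graphs of bounded slope, the ordered principal curvatures and Hessian eigenvalues have the same signs and comparable sizes. So $\varphi$ satisfies the Hessian form of (V), and (8) applies. Since $\partial_3\varphi$ has an interior maximum, $\nabla\varphi$ is not open, and so it is constant. The vertical interval then extends above $z$, a contradiction.

Thus $\Gamma$ is the closed graph of a locally bounded function, which is therefore continuous.

**Step 5. An entire continuous graph in $\mathcal C$ is a plane.**

By Lemma 7, choose $\phi_j$ within $1/j$ of the graphing function on $D_{2j}$, with principal curvatures satisfying (7). Put $V=\nabla\phi_j/\sqrt{1+|\nabla\phi_j|^2}$ and $H_j=\operatorname{div}V$. Then $H_j^2\le-C\det DV$. In distributions,
$$2\det DV=2\operatorname{div}(H_jV)-\sum_{i,i'}\partial_i\partial_{i'}(V_iV_{i'}).$$
Test with $\zeta^2$, where $\zeta$ is a standard cutoff between $D_j$ and $D_{2j}$. Since $|V|\le1$,
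$$\int\zeta^2H_j^2\le C\int\zeta|\nabla\zeta||H_j|+C\int|D^2(\zeta^2)|.$$
In two dimensions this yields $\int_{D_j}H_j^2\le C$.

A subsequence of $|H_j|$ converges weakly in $L^2_{\rm loc}$ to some $\bar H\in L^2(\mathbb R^2)$. For each fixed $M$, square integrability implies
$$R^{-1}\int_{D_{MR}}\bar H\longrightarrow0\qquad(R\to\infty).$$
Choose $R_i\to\infty$ such that $(P/R_i,N/R_i)$ converges to $(P_\infty,N_\infty)\in\mathcal C$. The convergence also holds in $L^1_{\rm loc}$, because $|\Gamma_\infty|=0$.

For $j_i\to\infty$ sufficiently fast, the functions $R_i^{-1}\phi_{j_i}(R_i\,\cdot)$ have mean curvature tending to zero in $L^1_{\rm loc}$, and their epigraphs converge to $P_\infty$. By (6), $P_\infty$ minimizes perimeter. By (B) it is a half-space, and by (10) so is $P$. ∎

## 8. Proof of the Theorem

**Cases (a) and (b).** By Propositions 9 and 11 and compactness, there is $l_1\ge l_0$ such that

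$$\Phi_Z(z,l)\le\epsilon_0\qquad(z\in Z,\ l\ge l_1).\tag{11}$$

Iterating Proposition 10 down from arbitrarily large scales gives $\Phi_Z(z,l)\le l^{-1/10}$ for $l\ge l_1$.

The optimal directions at scales $l$ and $2l$ therefore differ by at most $Cl^{-1/10}$. They converge, at that rate, to a unit vector $e$. Comparing large balls shows that $e$ does not depend on $z$. If $v(x)\ge0\ge v(\tilde x)$, choose $z\in Z$ on the segment between these points. We obtain
$$(\tilde x-x)\cdot e\le C'(1+|\tilde x-x|)^{9/10},$$
with $C'$ independent of $x,\tilde x$.

Fix a unit vector $\xi$ with $\xi\cdot e>0$. Together with Corollary 2, this estimate shows that for each $\sigma<1$ there is $t_\sigma$ such that

$$u(x)\ge-\sigma\ \text{ and }\ u(x+t\xi)\le\sigma\quad\Longrightarrow\quad t<t_\sigma.\tag{12}$$

We finish by the sliding method, as in [BHM]. Call $t>0$ *bad* if $\sup(u-u(\cdot+t\xi))>0$. For bad $t$, translate along a maximizing sequence to get a solution $\bar u$ for which the supremum is attained at $0$. Then
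$$\bar u(0)>\bar u(t\xi),\qquad f(\bar u(0))\le f(\bar u(t\xi)).$$
These two values cannot both lie within $1/L$ of the same endpoint $\pm1$, since $f$ is strictly increasing there. Thus, with $\sigma=1-1/(2L)$, there is $x$ such that

$$u(x)>u(x+t\xi),\qquad u(x)\ge-\sigma,\qquad u(x+t\xi)\le\sigma.\tag{13}$$

By (12), the bad values are bounded. Suppose there are any, and let $t_*>0$ be their supremum. By continuity, $u\le u(\cdot+t_*\xi)$. Take bad $t_j\to t_*$ and corresponding points $x_j$ from (13). A limit $\bar u$ of $u(\cdot+x_j)$ satisfies
$$\bar u\le\bar u(\cdot+t_*\xi),\qquad\bar u(0)=\bar u(t_*\xi)\in[-\sigma,\sigma].$$
By the strong maximum principle, $\bar u$ has period $t_*\xi$. Large multiples of this period contradict (12), applied with any $\sigma'\in(\sigma,1)$.

So $u$ is nondecreasing in every direction $\xi$ with $\xi\cdot e>0$. Hence $u=U(x\cdot e)$, where $U$ is nondecreasing, $U(\pm\infty)=\pm1$ and $U''=h'(U)$. The first integral gives $U'=\sqrt{2h(U)}$, so $U$ is a translate of $g$.

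**Case (c).** Suppose there are counterexamples $u_j$, for data $(F_j,f_j,g_j)$ with the same $n$ and $L$, with $\lambda=1$ and $\Lambda_j\to1$. The constants of Section 2 are uniform in $j$. Define $\mathcal C$ and $\mathcal F$ as before, except that the $k$-th rescaling is applied to $u_{j_k}$, where $j_k\to\infty$. Section 3 is unchanged.

Hypothesis (b) was used only for (9). That inequality now holds for large $j$, because $M\ge-I/\rho$ and ellipticity give
$$F_j(X-G'M)\le F_j(X)-\frac{\epsilon-n(\Lambda_j-1)}{\rho}\,G'.$$
Thus Proposition 9 holds for the new classes. The same compactness arguments give Proposition 10 and (11) for all sufficiently large $j$. The argument following (11) then shows that these $u_j$ are one-dimensional, a contradiction. ∎

## References

[AC] L. Ambrosio, X. Cabré, *Entire solutions of semilinear elliptic equations in $\mathbb R^3$ and a conjecture of De Giorgi*, J. Amer. Math. Soc. 13 (2000).

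[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[BD] I. Birindelli, F. Demengel, *One-dimensional symmetry for solutions of Allen Cahn fully nonlinear equations*, arXiv:1002.2137.

[BHM] H. Berestycki, F. Hamel, R. Monneau, *One-dimensional symmetry of bounded entire solutions of some elliptic equations*, Duke Math. J. 103 (2000).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CF] H. Chan, X. Fernández-Real, A. Figalli, E. Florit-Simon, J. Serra, *Stable solutions of the Allen–Cahn equation in dimension three are one-dimensional*, arXiv:2609.30194.

[CIL] M. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[CLL] L. Chen, J. Lan, H. Liu, *The anisotropic De Giorgi conjecture in $\mathbb R^4$*, arXiv:2611.13745.

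[DKW] M. del Pino, M. Kowalczyk, J. Wei, *On De Giorgi's conjecture in dimension $N\ge9$*, Ann. of Math. 174 (2011).

[DM] J. Dolbeault, R. Monneau, *On a Liouville type theorem for isotropic homogeneous fully nonlinear elliptic equations in dimension two*, Ann. Sc. Norm. Super. Pisa (5) 2 (2003).

[DS] D. De Silva, O. Savin, *Symmetry of global solutions to a class of fully nonlinear elliptic equations in 2D*, Indiana Univ. Math. J. 58 (2009); arXiv:math/0702231.

[FV] A. Farina, E. Valdinoci, *Rigidity results for elliptic PDEs with uniform limits: an abstract framework with applications*, Indiana Univ. Math. J. 60 (2011).

[GG] N. Ghoussoub, C. Gui, *On a conjecture of De Giorgi and some related problems*, Math. Ann. 311 (1998).

[Gi] E. Giusti, *Minimal Surfaces and Functions of Bounded Variation*, Birkhäuser, 1984.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

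[LL] Liu, Luo, Wang, Wei, Wei, Wu, *Stable De Giorgi conjecture of the Allen–Cahn equation in $\mathbb R^3$*, arXiv:2609.21680.

[O] OpenAI, *A positive resolution of De Giorgi's conjecture in dimension eight*, manuscript, September 2026.

[S1] O. Savin, *Regularity of flat level sets in phase transitions*, Ann. of Math. 169 (2009), 41–78.

[S2] O. Savin, *Entire solutions to a class of fully nonlinear elliptic equations*, Ann. Sc. Norm. Super. Pisa (5) 7 (2008), 369–405.

[Si] L. Simon, *Equations of mean curvature type in 2 independent variables*, Pacific J. Math. 69 (1977).

[T] N. Trudinger, *Comparison principles and pointwise estimates for viscosity solutions of nonlinear elliptic equations*, Rev. Mat. Iberoamericana 4 (1988).
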